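# A Finiteness Theorem for Metrically Elliptic Calabi–Yau Threefolds

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

A *Calabi–Yau threefold* will mean a smooth complex projective threefold $X$ with trivial canonical bundle and $h^1(\mathcal O_X)=h^2(\mathcal O_X)=0$. An *elliptic fibration* need not have a section. Every compact Riemannian manifold carries its volume measure, normalized to have total mass one.

Gross [7] proved that elliptic Calabi–Yau threefolds over rational surfaces form finitely many families up to birational equivalence. Filipazzi, Hacon and Svaldi [5] proved boundedness up to isomorphism, and [4] treats other fibrations and higher dimensions. Whether all Calabi–Yau threefolds form finitely many families is open. By [20], Theorem 1.8, finiteness holds for those with a Ricci-flat metric of diameter one and volume bounded below. So infinitely many families can arise only through collapse.

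Elliptic threefolds do collapse. Let $X$ be elliptic over a rational surface $B$, and shrink the fibres inside the Kähler cone. The Ricci-flat metrics then converge in the measured Gromov–Hausdorff sense to a space of the following kind [18, 8, 15, 16].

A *Kähler base* is a normal rational surface $B\subseteq\mathbf P^N$ with quotient singularities, together with a Kähler metric $g$ on a dense Zariski open set $B^\circ\subseteq B_{\rm reg}$, such that

- $g$ has finite volume and dominates a positive multiple of the Fubini–Study metric;
- the induced map from the metric completion of $(B^\circ,g)$ to $B$ is a homeomorphism.

We give $B$ the completed distance and the normalized volume of $g$. The base is *irreducible* if $TB^\circ$ is not a sum of two parallel complex line bundles. Limits of elliptic fibrations over $\mathbf P^2$, for instance, are always irreducible (Remark 4.3).

We prove a converse to the collapsing theorem.

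**Theorem 0.1.** *For every irreducible Kähler base $B$ there is an $\epsilon>0$ with the following property. Let $X$ be a compact Kähler threefold with trivial canonical bundle. Suppose some Ricci-flat Kähler metric on $X$ is within $\epsilon$ of $B$ in the measured Gromov–Hausdorff distance. Then $X$ is a Calabi–Yau threefold and has an elliptic fibration. In particular, these threefolds belong to finitely many algebraic families and have finitely many topological types.*

Three comments are in order.

First, the closeness hypothesis involves only the distance and the measure of $X$. The constant $\epsilon$ does not depend on the topology of $X$, on its Picard number, or on the degree of a polarization. In [4, 5, 7] a fibration is given, in [11] the underlying manifold is fixed, and in [20] there is no collapse. The closest earlier statements are those of Wilson [19] and Kollár [10] on the persistence of elliptic fibrations under small deformations. They concern one family at a time.

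Second, the analogue for K3 surfaces is false. The metrics of Gross and Wilson [9] collapse to $\mathbf P^1$, and arbitrarily small deformations of them have no elliptic fibration. In [7], threefolds differ from K3 surfaces because a Tate–Shafarevich group is finite. Here the difference is the vanishing of $H^0(B_{\rm reg},T_B\otimes K_B)$.

Third, the theorem does not settle the general finiteness question. It shows that infinitely many families cannot accumulate at an irreducible Kähler base. It does not show that every four-dimensional limit is of this form, and it says nothing about limits of other dimensions. The constant $\epsilon$ is not effective.

The main step holds in every dimension.

**Theorem 0.2.** *Let $n\ge3$, and let $B\subseteq\mathbf P^N$ be a normal projective variety of dimension $n-1$ with*
$$H^0(B_{\rm reg},\Omega^p)=0\qquad\text{for }p=2,\ n-2,\ n-1 .$$
*Let $X_i$ be compact Ricci-flat Kähler $n$-folds with trivial canonical bundle, converging in the Gromov–Hausdorff sense to a compact space $Z$. Let $\phi_i:X_i\to\mathbf P^N$ be smooth, uniformly Lipschitz maps such that*

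*a) $\phi_i$ converges uniformly to a homeomorphism $Z\to B$;*

*b) $\|\bar\partial\phi_i\|_{L^2}\to0$;*

*c) $\liminf\|\Lambda^{n-1}\partial\phi_i\|_{L^2}>0$.*

*Then for large $i$ we have $H^2(X_i,\mathcal O)=0$, and there are holomorphic maps $f_i:X_i\to\mathbf P^N$ with $\sup d(f_i,\phi_i)\to0$. The Stein factorization of $f_i$ is an elliptic fibration.*

The hypothesis on $B$ holds if $B$ is klt and rationally connected [6]. When the $X_i$ are simply connected with holonomy $SU(n)$, it follows from [4] that they are birationally bounded. Some hypothesis on $B$ is needed: a general complex torus near the product of an abelian variety and a small elliptic curve has no fibration.

Without collapse, almost holomorphic sections are corrected to holomorphic ones using a uniform estimate for $\bar\partial$, as in [3, 12]. Here no such estimate is available at the outset, because $\phi_i^*\mathcal O(1)$ is flat along the fibres. We therefore divide $\bar\partial$ by its largest small singular value and pass to the limit. The result is a nonzero derivation from the section ring of $B$ to its canonical module, and the hypothesis on $B$ forbids this. The passage from $(0,1)$-forms to vertical vector fields is an approximate form of an argument of Takegoshi [17].

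## §1. Generalities on Collapsing Ricci-Flat Manifolds

Let $(X_i,\omega_i)$ be compact connected Ricci-flat Kähler $n$-folds of bounded diameter, with normalized measures $\mu_i$. Suppose they converge in the measured Gromov–Hausdorff sense to $(Z,\mu)$. The measure $\mu$ has full support. Let $\Omega_i$ be a parallel holomorphic volume form of length one.

We write $\|\cdot\|$ for the norm of $L^2(\mu_i)$. Constants $C,c$ are independent of $i$. We pass to subsequences freely, and often omit the index $i$.

We use the following standard facts.

**(1.1)** The Poincaré inequality and the Sobolev embedding $W^{1,2}\subseteq L^{2n/(n-1)}$ hold on $(X_i,\mu_i)$ with uniform constants [14].

**(1.2)** A sequence of functions bounded in $W^{1,2}$ has a subsequence converging strongly in $L^2$ to a function on $Z$ [1, 2].

**(1.3)** Every Lipschitz function $f$ on $Z$ is the limit, uniformly and strongly in $W^{1,2}$, of smooth uniformly Lipschitz functions $f_i$. Strong $W^{1,2}$ convergence is preserved by the heat flow $P_t$ and by composition with smooth maps. If $u_i$ is bounded in $W^{1,2}$ and converges to $u$ in $L^2$, then $\langle du_i,df_i\rangle$ converges weakly to $\langle du,df\rangle$. See [1].

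**Definition 1.1.** A sequence $t_i$ of sections of Hermitian bundles with unitary connections is *tame* if, for every $\delta>0$, there is a sequence $t_i'$ bounded in $W^{1,2}$ with $\limsup\|t_i-t_i'\|\le\delta$.

**Lemma 1.2.** *If $t_i$ is tame, then $|t_i|^2$ is uniformly integrable. The tensor product of a tame sequence with a uniformly bounded tame sequence is tame. A tame sequence of functions has a subsequence converging strongly in $L^2$.*

*Proof:* By (1.1), $t_i'$ is bounded in some $L^q$ with $q>2$. This gives the first claim. It also allows us to replace $t_i'$ by $t_i'\min(1,R/|t_i'|)$ for large $R$, so the approximants may be taken bounded in $L^\infty\cap W^{1,2}$. The second claim follows from this, and the third from (1.2). $\bullet$

Let $L_i$ be Hermitian line bundles with unitary connections $A_i$ of uniformly bounded curvature. We do not assume that the curvature has type $(1,1)$. Fix $k$, and write $\nabla=\nabla'+\nabla''$ for the connection on a tensor bundle twisted by $L^k$. Since the Ricci curvature vanishes,
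$$\nabla'^*\nabla'-\nabla''^*\nabla''=K,\qquad |K|\le C. \tag{1.4}$$
On $(0,*)$-forms with values in $L^k$, the operator $\mathcal D_A=\bar\partial_A+\bar\partial_A^*$ satisfies the Lichnerowicz formula
$$2\mathcal D_A^2=\nabla^*\nabla+K',\qquad |K'|\le C. \tag{1.5}$$

**Lemma 1.3.** *Fix $p>2n$. If $|\mathcal D_At|\le C|t|+f$ with $f\ge0$, then $\sup|t|\le C'(\|t\|+\|f\|_{L^p})$.*

*Proof:* Take $\eta>\|f\|_{L^p}$ and put $w=(|t|^2+\eta^2)^{1/2}$. Then $|\mathcal D_At|\le hw$, where $h=C+1+f/\eta$ is bounded in $L^p$. Apply (1.5) to $t$ and pair with $w^{2q}t$, for $q\ge0$. This gives
$$\int w^{2q}|\nabla t|^2\le C(q+1)\int h\,w^{2q+1}|\nabla t|+C\int w^{2q+2}.$$
Since $|dw|\le|\nabla t|$, we obtain
$$\int w^{2q}|dw|^2\le C(q+1)^2\int h^2w^{2q+2}.$$
Here $h^2$ is bounded in $L^{p/2}$ and $p/2>n$. Moser iteration with (1.1) gives $\sup w\le C\|w\|$. $\bullet$

Call a sequence $t_i$ of tensors with values in $L_i^k$ *almost holomorphic* if it is bounded in $W^{1,2}$ and $\|\nabla''t_i\|\to0$. Such sequences satisfy unique continuation.

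**Lemma 1.4.** *Let $t_i$ be almost holomorphic, and let $G_i\subseteq X_i$ be sets with $\mu_i(G_i)\ge\delta>0$. If $\int_{G_i}|t_i|^2d\mu_i\to0$, then $\|t_i\|\to0$.*

*Proof:* Put $q=|t|^2$. Fix $0<a<a'$ and let $\ell=\log(a'/a)$. Let $h(q)$ equal $0$ for $q\le a$, equal $1$ for $q\ge a'$, and equal $\ell^{-1}\log(q/a)$ in between. Put $\chi(q)=h(q)/q$. Both $\chi$ and $q\chi'$ are bounded.

Apply (1.4) to $t$ and pair with $\chi(q)t$. We have $\partial q=\langle\nabla't,t\rangle+\langle t,\nabla''t\rangle$, and every term containing $\nabla''t$ has integral tending to zero. Hence
$$\int\chi|\nabla't|^2+\chi'|\partial q|^2\le C\int h+o(1).$$
Up to terms of the same kind, $|\partial q|^2\le q|\nabla't|^2$. Since $\chi/q+\chi'=h'/q=\ell\,(h')^2$, it follows that
$$\int|d(h(q))|^2\le C/\ell+o(1),$$
with $C$ independent of $a$ and $a'$.

For large $i$, the function $h(q)$ vanishes on a set of measure at least $\delta/2$. The Poincaré inequality then gives
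$$\limsup\mu_i\{q\ge a'\}\le C/(\delta\ell).$$
Let $a\to0$. As $a'$ is arbitrary, $t_i\to0$ in measure, and so in $L^2$ by Lemma 1.2. $\bullet$

## §2. Direct Images of Almost Holomorphic Forms

In this section and the next we assume the hypotheses of Theorem 0.2. It suffices to prove the conclusion along a subsequence of any given subsequence, so we may assume measured convergence.

Put $b=n-1$ and identify $Z$ with $B$. Let $L=\phi^*\mathcal O(1)$, with the pulled-back metric and connection $A$. Its curvature $F$ is a constant multiple of $\phi^*\omega_{FS}$. Thus $F$ is uniformly bounded, and $F^{0,2}\to0$ in $L^p$ for all finite $p$. The homogeneous coordinates pull back to almost holomorphic sections $x_0,\dots,x_N$ of $L$.

**Lemma 2.1.** *For every smooth form $\gamma$ on $\mathbf P^N$ with values in some $\mathcal O(k)$, the sequence $\phi_i^*\gamma$ is uniformly bounded and tame. If a smooth function $\chi$ vanishes on $B$, then $\|d(\chi\circ\phi_i)\|\to0$. Moreover $\mu(B_{\rm sing})=0$.*

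*Proof:* Let $x$ be one of the $x_j$. By (1.4), $\nabla^*\nabla x=2\nabla''^*\nabla''x+Kx$. Put
$$x'=(1+\nabla^*\nabla)^{-1}(x+Kx).$$
Then $\|x-x'\|_{W^{1,2}}\le2\|\nabla''x\|\to0$. Both $d_A\nabla x'=Fx'$ and $d_A^*\nabla x'$ are bounded in $L^2$. The Bochner formula for $1$-forms therefore bounds $\nabla x'$ in $W^{1,2}$, and $\nabla x$ is tame.

The pull-back of a smooth $1$-form is a combination of the forms $x_j\nabla x_l-x_l\nabla x_j$ and their conjugates, with uniformly Lipschitz coefficients. Lemma 1.2 now gives the first claim.

If $\chi$ vanishes on $B$, then $\chi_i=\chi\circ\phi_i\to0$ uniformly. For any $t_i'$ bounded in $W^{1,2}$ we get $\int\langle d\chi_i,t_i'\rangle=\int\langle\chi_i,d^*t_i'\rangle\to0$. As $d\chi_i$ is tame, it tends to zero.

Finally, choose a homogeneous polynomial $P$ vanishing on $B_{\rm sing}$ but not on $B$. If $\mu(B_{\rm sing})>0$, then Lemma 1.4 gives $\|\phi_i^*P\|\to0$. This is impossible because $\mu$ has full support. $\bullet$

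By hypothesis c) and the Lipschitz bound, there is a $\delta>0$ such that
$$G_i=\{|\Lambda^b\partial\phi_i|\ge\delta\}$$
has measure at least $2\delta$. Since $\mu(B_{\rm sing})=0$, after decreasing $\delta$ we may shrink $G_i$ so that it lies over a compact part of one coordinate chart of $\mathbf P^N$ and has measure at least $\delta$. We take coordinates $(z_1,\dots,z_b,z')$ in which $B=\{z'=0\}$. Since $d(z'\circ\phi_i)\to0$ there by Lemma 2.1, we may also arrange that
$$|\partial(z_1\circ\phi_i)\wedge\dots\wedge\partial(z_b\circ\phi_i)|\ge\delta\quad\text{on }G_i .$$

On $G_i$, call the span of the $\partial(z_j\circ\phi_i)$ *horizontal*. Its orthogonal complement among $(1,0)$-forms is a line, with a local unit generator $\theta$. Every $(p,0)$-form decomposes as $\psi=\psi^h+\theta\wedge\psi'$ with $\psi^h$ and $\psi'$ horizontal.

Let $\psi_i$ be an almost holomorphic sequence of $(p,0)$-forms with values in $L^k$, where $0\le p\le b$. For a smooth $(2b-p)$-form $\gamma$ on $\mathbf P^N$ with values in $\mathcal O(-k)$, define
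$$w_i(\gamma)=\frac{\psi_i\wedge\phi_i^*\gamma\wedge\omega_i}{\omega_i^n},\qquad T_\psi(\gamma)=\lim\int w_i(\gamma)\,d\mu_i .$$
The functions $w_i(\gamma)$ are tame. After passing to a subsequence they converge strongly, for every $\gamma$, to functions $w(\gamma)$ on $B$.

**Proposition 2.2.** *$T_\psi$ is given on $B_{\rm reg}$ by an element of $H^0(B_{\rm reg},\Omega^p(k))$. If this element is zero, then $\int_{G_i}|\psi_i^h|^2d\mu_i\to0$.*

*Proof:* Let $\gamma$ be supported away from $B_{\rm sing}$. By Lemma 2.1, $T_\psi(\gamma)$ depends only on the restriction of $\gamma$ to $B_{\rm reg}$. So $T_\psi$ is a current on $B_{\rm reg}$. Since $\bar\partial\phi_i\to0$, it vanishes on forms of every type other than $(b-p,b)$.

Let $\gamma'$ have type $(b-p,b-1)$, and apply Stokes' theorem to $\psi\wedge\phi^*\gamma'\wedge\omega$. The term containing $\bar\partial_A\psi$ tends to zero. For reasons of type, the term containing $\partial_A\psi$ is bounded by $C\|\nabla\psi\|\,\|\bar\partial\phi\|$. Hence $T_\psi(\bar\partial\gamma')=0$. A $\bar\partial$-closed current of bidegree $(p,0)$ is a holomorphic form.

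Suppose this form is zero. We have $w(\chi\gamma)=\chi w(\gamma)$ for smooth functions $\chi$. By hypothesis a), these functions are dense in the continuous functions on $Z$. Since $\mu(B_{\rm sing})=0$, we get $w(\gamma)=0$ almost everywhere, and so $\|w_i(\gamma)\|\to0$.

Take $\gamma=dz_I\wedge d\bar z_1\wedge\dots\wedge d\bar z_b$ with $|I|=b-p$, multiplied by a cutoff and a local frame. Up to an error $O(|\bar\partial\phi||\psi|)$, only the $\theta\wedge\bar\theta$ component of $\omega$ contributes to $w_i(\gamma)$. This component kills $\theta\wedge\psi'$, so these functions recover the coefficients of $\psi^h$ on $G_i$. The error tends to zero in $L^2$ by uniform integrability. $\bullet$

For $p=0$, Lemma 1.4 shows that $T_\psi=0$ implies $\|\psi_i\|\to0$.

**Proposition 2.3.** *For large $i$, the Laplacian on $(0,2)$-forms on $X_i$ is bounded below by a positive constant. In particular $H^2(X_i,\mathcal O)=0$. There are $(0,1)$-forms $a_i$ with $\sup|a_i|\to0$ such that $\bar\partial_A+a_i$ is a holomorphic structure on $L_i$.*

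*Proof:* Suppose the first claim fails. The Bochner formula and conjugation give $(2,0)$-forms $\sigma_i$ with $\|\sigma_i\|=1$ and $\|\nabla\sigma_i\|\to0$. Let $\tau_i$ be the $(n-2,0)$-form obtained by contracting $\Omega_i$ with the metric dual of $\bar\sigma_i$. Both sequences are almost holomorphic, and $T_\sigma=T_\tau=0$ by the hypothesis on $B$.

On $G_i$ write $\sigma=\sigma^h+\theta\wedge\sigma'$. Then $|\tau^h|$ is a fixed positive multiple of $|\sigma'|$. So Proposition 2.2 gives $\int_{G_i}|\sigma_i|^2d\mu_i\to0$, contradicting Lemma 1.4.

The form $F^{0,2}$ is $\bar\partial$-closed. We may therefore solve
$$\bar\partial a=-F^{0,2},\qquad \bar\partial^*a=0,\qquad \|a\|\le C\|F^{0,2}\|.$$
Lemma 1.3 gives $\sup|a|\to0$, and $(\bar\partial_A+a)^2=F^{0,2}+\bar\partial a=0$. $\bullet$

From now on $\bar\partial$ on $L^k$ means $\bar\partial_A+ka$. Covariant derivatives are still taken with $A$.

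For a $(0,1)$-form $\beta$ with values in $L^k$, let $v_\beta$ be the section of $T^{1,0}\otimes L^k$ obtained by raising the index. Put $u_\beta=\iota_{v_\beta}\Omega$. This is a $(b,0)$-form which depends complex linearly on $\beta$.

**Lemma 2.4.** *Let $k\ge1$, and let $\beta_i$ be $(0,1)$-forms with values in $L^k$, bounded in $L^2$, with $\bar\partial\beta_i=0$ and $\|\bar\partial^*\beta_i\|\to0$. Then $\|d\phi(v_\beta)\|\to0$ and $u_\beta$ is almost holomorphic. If $T_{u_\beta}=0$, then $\|\beta_i\|\to0$.*

*Proof:* We have $\|\mathcal D_A\beta\|\to0$, so $\beta$ is bounded in $W^{1,2}$ by (1.5). The Bochner–Kodaira formula involves only the $(1,1)$ part of $F$. It reads
$$\|\bar\partial_A\beta\|^2+\|\bar\partial_A^*\beta\|^2=\|\nabla''\beta\|^2+c_0k\int\bigl(|\partial\phi(v_\beta)|^2-|\bar\partial\phi(\bar v_\beta)|^2\bigr)\,d\mu_i,$$
where $c_0>0$ is a normalizing constant. The left side tends to zero. So does the negative term, by uniform integrability. This proves the first two claims.

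On $G_i$, the component of $v_\beta$ annihilated by $\theta$ is bounded by $C|d\phi(v_\beta)|$. The other component has length a fixed multiple of $|u_\beta^h|$. The last claim thus follows from Proposition 2.2 and Lemma 1.4. $\bullet$

## §3. Small Eigenvalues and the Proof of Theorem 0.2

Put
$$R=\bigoplus_{k\ge0}H^0(B,\mathcal O(k)),\qquad M=\bigoplus_{k\ge0}H^0(B_{\rm reg},K_B(k)).$$
The ring $R$ is finitely generated, and $M$ is a graded $R$-module. Since $B$ is normal, $R_k=H^0(B_{\rm reg},\mathcal O(k))$. Fix $m\ge1$ such that $R$ has a presentation with generators and relations in degrees at most $m$.

**Lemma 3.1.** *Let $D:R_k\to M_k$, for $1\le k\le m$, be linear maps with $D(st)=sD(t)+tD(s)$ whenever $\deg s+\deg t\le m$. Then $D=0$.*

*Proof:* The values of $D$ on the generators define a derivation from the polynomial ring to $M$, and it kills the relations. So $D$ extends to a derivation $R\to M$ of degree zero.

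Localize at the homogeneous coordinates $x_j$ and take degree zero parts. We obtain a derivation $\mathcal O\to K_B$ on $B_{\rm reg}$, that is, a section of $T_B\otimes K_B\cong\Omega^{n-2}$. This section vanishes by hypothesis.

Thus $D(s/x_j^k)=0$ for all $s\in R_k$. In particular the forms $D(x_j)/x_j$ glue to a section of $K_B$ on $B_{\rm reg}$, which also vanishes. Hence $D=0$. $\bullet$

Every $s\in R_k$ extends holomorphically to $\mathbf P^N$ near each point of $B$. A partition of unity gives a smooth section $\tilde s$ of $\mathcal O(k)$ extending $s$, with $\bar\partial\tilde s=0$ at all points of $B$. We choose $\tilde s$ to depend linearly on $s$. The sequence $\phi_i^*\tilde s$ is almost holomorphic.

Let $r_k=\dim R_k$, and let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $\Box=\bar\partial^*\bar\partial$ on sections of $L_i^k$. Let $V_k$ be the span of the first $r_k$ eigensections, and let $P$ be the orthogonal projection onto $V_k$. Put
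$$s^{(i)}=P(\phi_i^*\tilde s).$$

**Proposition 3.2.** *Let $1\le k\le m$.*

*1) $\lambda_{r_k}\to0$, and $\lambda_{r_k+1}\ge c>0$ for large $i$.*

*2) For $t\in V_k$, we have $\sup|t|\le C\|t\|$ and $\sup|\bar\partial t|\le C\|\bar\partial t\|$.*

*3) $s^{(i)}-\phi_i^*\tilde s\to0$ uniformly and in $W^{1,2}$. For large $i$, the map $s\mapsto s^{(i)}$ is an isomorphism $R_k\to V_k$, and it and its inverse are uniformly bounded.*

*Proof:* The norm $\|\phi_i^*\tilde s\|$ converges to the $L^2(\mu)$ norm of $s$, which is positive for $s\ne0$. The min-max principle gives $\lambda_{r_k}\to0$.

Suppose $\lambda_{r_k+1}\to0$ along a subsequence. Then there are $r_k+1$ orthonormal almost holomorphic sequences of sections. Their direct images lie in $R_k$, so some fixed nontrivial linear combination has direct image zero. By Proposition 2.2 and Lemma 1.4 this combination tends to zero, contradicting orthonormality. This proves 1).

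Let $t\in V_k$ be a unit eigensection with eigenvalue $\lambda$. If $\lambda>0$, then $t+\lambda^{-1/2}\bar\partial t$ is an eigenvector of $\bar\partial+\bar\partial^*$ with eigenvalue $\lambda^{1/2}$, and Lemma 1.3 bounds it uniformly. If $\lambda=0$, apply that lemma to $t$ itself. Since $r_k$ is fixed, 2) follows.

Put $t=(1-P)\phi_i^*\tilde s$. Then $c\|t\|^2\le\|\bar\partial t\|^2\to0$, and (1.5) gives convergence in $W^{1,2}$. By 2), $\bar\partial t$ is uniformly bounded, so it tends to zero in every $L^p$ with $p$ finite. Lemma 1.3 gives uniform convergence. The last statement follows from the convergence of norms and the equality of dimensions. $\bullet$

**Proposition 3.3.** *For large $i$ and $1\le k\le m$, every element of $V_k$ is holomorphic.*

*Proof:* Let $\epsilon_i$ be the largest of the operator norms of $\bar\partial$ on $V_1,\dots,V_m$. Then $\epsilon_i\to0$. Suppose $\epsilon_i>0$ along a subsequence. For $s\in R_k$ put
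$$\beta_i(s)=\epsilon_i^{-1}\,\bar\partial s^{(i)}.$$
These forms are $\bar\partial$-closed. They are uniformly bounded by Proposition 3.2, and $\|\bar\partial^*\beta_i(s)\|\le C\epsilon_i$. By Lemma 2.4, after passing to a subsequence we obtain linear maps
$$D:R_k\to M_k,\qquad D(s)=T_{u_{\beta(s)}}.$$

We claim that $D$ satisfies the Leibniz rule. Let $s\in R_k$ and $t\in R_l$, with $k+l\le m$. Put
$$e_i=s^{(i)}t^{(i)}-(st)^{(i)},\qquad \gamma_i=\epsilon_i^{-1}\bar\partial e_i=s^{(i)}\beta_i(t)+t^{(i)}\beta_i(s)-\beta_i(st).$$
Proposition 3.2 gives $\|e_i\|\to0$. We shall show that $\|\gamma_i\|\to0$.

For $\beta=\beta_i(t)$ we have
$$\bar\partial_A^*(s^{(i)}\beta)=s^{(i)}\bar\partial_A^*\beta-\nabla_{v_\beta}s^{(i)}.$$
The first term tends to zero in $L^2$. In the second we may replace $s^{(i)}$ by $\phi_i^*\tilde s$, because $\beta$ is uniformly bounded and the difference tends to zero in $W^{1,2}$. The result is bounded by $C|d\phi(v_\beta)|$, which tends to zero in $L^2$ by Lemma 2.4. The same holds with $s$ and $t$ exchanged. Since $\sup|a|\to0$, we conclude that
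$$\epsilon_i^{-1}\|\Box e_i\|=\|\bar\partial^*\gamma_i\|\to0 .$$

Now split $e_i=Pe_i+(1-P)e_i$. By the definition of $\epsilon_i$,
$$\epsilon_i^{-1}\|\bar\partial Pe_i\|\le\|e_i\|\to0 .$$
By the spectral gap of Proposition 3.2,
$$\epsilon_i^{-1}\|\bar\partial(1-P)e_i\|\le c^{-1/2}\epsilon_i^{-1}\|\Box e_i\|\to0 .$$
Hence $\|\gamma_i\|\to0$.

By the definition of the direct image and Proposition 3.2, multiplying a sequence by $s^{(i)}$ multiplies its direct image by $s$. Therefore $D(st)=sD(t)+tD(s)$, as claimed.

Lemma 3.1 gives $D=0$. By Lemma 2.4, $\|\beta_i(s)\|\to0$ for every $s$. Apply this to bases of $R_1,\dots,R_m$ and use Proposition 3.2, 3). The operator norm of $\epsilon_i^{-1}\bar\partial$ then tends to zero on each $V_k$, which contradicts the definition of $\epsilon_i$. $\bullet$

*Proof of Theorem 0.2:* The vanishing of $H^2(X_i,\mathcal O)$ is part of Proposition 2.3. It implies that $X_i$ is projective.

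The sections $x_0^{(i)},\dots,x_N^{(i)}$ are holomorphic and uniformly close to $x_0,\dots,x_N$. So they have no common zero, and they define holomorphic maps $f_i$ with $\sup d(f_i,\phi_i)\to0$.

The image of $f_i$ has dimension at most $b$. This is clear if $N=b$. Otherwise, a linear subspace of codimension $b+1$ which misses $B$ also misses $f_i(X_i)$ for large $i$. On the other hand, hypotheses b) and c) give
$$\int f_i^*\omega_{FS}^b\wedge\omega_i=\int\phi_i^*\omega_{FS}^b\wedge\omega_i>0 .$$
So the image has dimension exactly $n-1$. A general fibre of the Stein factorization is a smooth connected curve, and it has genus one by adjunction. $\bullet$

## §4. Proof of the Main Theorem

Let $B$ be an irreducible Kähler base. Holomorphic forms on $B_{\rm reg}$ extend to a resolution, because the singularities are quotient singularities [6]. The resolution is rational, and its exceptional curves have negative definite intersection matrix. Hence
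$$H^0(B_{\rm reg},\Omega^1)=H^0(B_{\rm reg},\Omega^2)=0,\qquad H^1(B_{\rm reg},\mathbf C)=0. \tag{4.1}$$

Let $X_i$ be Ricci-flat Kähler threefolds with trivial canonical bundle which converge to $B$ in the measured Gromov–Hausdorff sense. Write $J_i$ for their complex structures. We must show that the $J_i$ converge to the complex structure of $B$ or to its conjugate.

For a Lipschitz function $f$ on $B$, let $f_i$ denote approximants as in (1.3). The sequence $df_i$ is tame. Indeed, for fixed $t>0$ the Bochner formula bounds the Hessian of $P_tf_i$ in $L^2$. Moreover $\|d(f_i-P_tf_i)\|$ converges to $\|d(f-P_tf)\|$, which tends to zero with $t$.

The inclusion $B\to\mathbf P^N$ is Lipschitz. Embed $\mathbf P^N$ in a Euclidean space, approximate the components by (1.3), and project back to $\mathbf P^N$. This gives smooth uniformly Lipschitz maps $\phi_i:X_i\to\mathbf P^N$ satisfying hypothesis a) of Theorem 0.2. For every smooth function $\chi$ on $\mathbf P^N$, the functions $\chi\circ\phi_i$ converge to $\chi|_B$ strongly in $W^{1,2}$.

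After passing to a subsequence, there are bounded measurable forms $\omega_\infty$ and $\Omega_\infty$ on $B^\circ$ such that, strongly in $L^2$,
$$\begin{aligned}
\langle\nabla f_i,\nabla h_i\rangle&\to g(\nabla f,\nabla h),\\
\omega_i(\nabla f_i,\nabla h_i)&\to\omega_\infty(\nabla f,\nabla h),\\
\Omega_i(\nabla f_i,\nabla h_i,\nabla u_i)&\to\Omega_\infty(\nabla f,\nabla h,\nabla u)
\end{aligned} \tag{4.2}$$
for all Lipschitz functions $f,h,u$. To see this, note that the left sides are tame, and that (1.3) identifies the first limit. Define the two forms by taking limits on the coordinate functions $y_a$ of countably many charts. For general $f$, write $df=\sum c_a\,dy_a$ on a chart and approximate the $c_a$ in $L^2$ by continuous functions. The first line of (4.2) shows that the same combination approximates $df_i$.

The values of the left sides of (4.2) on four coordinate functions lie in a compact set, namely the set of values given by four bounded vectors in $\mathbf C^3$. So the limits also lie in this set almost everywhere. In other words:

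**(4.3)** For almost every $y\in B^\circ$ there is a real linear isometry of $T_yB^\circ$ onto a subspace $H\subseteq\mathbf C^3$ under which the standard forms $\omega_0,\Omega_0$ restrict to $\omega_\infty,\Omega_\infty$.

**Lemma 4.1.** *For almost every $y$, the subspace $H$ is complex.*

*Proof:* Put $\alpha=*\Omega_\infty$, a bounded complex $1$-form on $B^\circ$. Since $g$ has finite volume and dominates a multiple of the Fubini–Study metric, $\alpha$ defines a current on $B_{\rm reg}$.

The form $\Omega_i$ is parallel. So it is orthogonal to $\phi_i^*d\gamma$ for every smooth $2$-form $\gamma$ on $\mathbf P^N$. By (4.2), $\int_{B^\circ}\alpha\wedge d\gamma=0$. Thus $\alpha$ is closed on $B_{\rm reg}$, and by (4.1) we can write $\alpha=dW$, with $W=W_1+\sqrt{-1}\,W_2$. The gradient of $W$ is bounded on $(B^\circ,g)$, so $W$ extends to a Lipschitz function on $B$.

Let $e_5,e_6$ be an orthonormal basis of $H^\perp$. On $\mathbf C^3$ we have $*\Omega_0=-\sqrt{-1}\,\Omega_0$. It follows that $\alpha$ is the restriction to $H$ of
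$$\lambda=\pm\sqrt{-1}\,\Omega_0(e_5,e_6,\cdot).$$
The form $\lambda$ is complex linear and vanishes on $H^\perp$. So the vectors dual to its real and imaginary parts lie in $H$, and the complex structure takes the first to the second. Hence, almost everywhere,
$$\omega_\infty(\nabla W_1,\nabla W_2)=|\nabla W_1|^2=|\nabla W_2|^2 .$$

On $X_i$, the integral of $\omega_i(\nabla W_{1,i},\nabla W_{2,i})$ is a multiple of $\int dW_{1,i}\wedge dW_{2,i}\wedge\omega_i^2$, which is zero. Passing to the limit gives $dW=0$. Thus $\lambda=0$, so $e_5$ and $e_6$ are linearly dependent over $\mathbf C$. Therefore $H^\perp$ and $H$ are complex. $\bullet$

So $\omega_\infty$ is the fundamental form of a measurable orthogonal almost complex structure $J'$ on $B^\circ$.

**Lemma 4.2.** *$J'$ is parallel, and equals $\pm J_B$, where $J_B$ is the complex structure of $B$.*

*Proof:* Near a given point of $B^\circ$, choose coordinates $p_a=P_ty_a$, for $1\le a\le4$. Here the $y_a$ are smooth and compactly supported in $B^\circ$, and $t>0$ is small. This is possible by interior regularity for the heat equation. The approximants $p_{a,i}=P_ty_{a,i}$ are uniformly Lipschitz and have Hessians bounded in $L^2$.

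On $X_i$ put $g^{ab}=\langle\nabla p_a,\nabla p_b\rangle$ and $\omega^{ab}=\langle J_i\nabla p_a,\nabla p_b\rangle$. These functions are bounded in $W^{1,2}$. By (1.3), their derivatives along $\nabla p_c$ converge weakly to those of their limits. The identity
$$2\,{\rm Hess}\,p_a(\nabla p_b,\nabla p_c)=\langle\nabla g^{ab},\nabla p_c\rangle+\langle\nabla g^{ac},\nabla p_b\rangle-\langle\nabla g^{bc},\nabla p_a\rangle$$
then shows that these components of the Hessian converge weakly to the corresponding components on $B^\circ$.

Since $J_i$ is parallel,
$$\langle\nabla\omega^{ab},\nabla p_c\rangle={\rm Hess}\,p_b(\nabla p_c,J_i\nabla p_a)-{\rm Hess}\,p_a(\nabla p_c,J_i\nabla p_b). \tag{4.4}$$
On the chart write $J'\nabla p_a=\sum_d c_{ad}\nabla p_d$, and approximate the $c_{ad}$ in $L^2$ by continuous functions. By (4.2) and Lemma 4.1, the resulting combination of the $\nabla p_{d,i}$ approximates $J_i\nabla p_{a,i}$ in $L^2$ over the chart, with arbitrarily small limiting error. The Hessians are bounded in $L^2$, so (4.4) passes to the limit with $J'$ in place of $J_i$. The limiting identity says that $\nabla J'=0$ weakly. Hence $J'$ is smooth and parallel.

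As $B^\circ$ is connected, $\omega_\infty$ is either everywhere anti-self-dual or everywhere self-dual. In the first case $J'$ commutes with $J_B$, and the eigenspaces of $J'J_B$ split $TB^\circ$ into two parallel complex line bundles. This contradicts irreducibility.

In the second case $\omega_\infty=c\,\omega_g+{\rm Re}\,\sigma$, where $\omega_g$ is the Kähler form of $g$ and $\sigma$ is a parallel holomorphic $2$-form. The volume is finite, so $\int\sigma\wedge\bar\sigma<\infty$ and $\sigma$ extends to $B_{\rm reg}$. By (4.1), $\sigma=0$. Hence $J'=\pm J_B$. $\bullet$

*Proof of Theorem 0.1:* Suppose no $\epsilon$ exists. Then there is a sequence $X_i$ as above, none of whose members is an elliptic Calabi–Yau threefold.

By Lemma 4.2, along a subsequence we have $J'=\pm J_B$. If the sign is negative, compose $\phi_i$ with complex conjugation on $\mathbf P^N$ and replace $B$ by its conjugate. So we may assume $J'=J_B$.

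The functions $|\bar\partial\phi_i|^2$ and $|\Lambda^2\partial\phi_i|^2$ are polynomials, with continuous coefficients, in the quantities in the first two lines of (4.2). They therefore converge to the corresponding functions for the inclusion $(B^\circ,g)\to\mathbf P^N$. This inclusion is a holomorphic immersion, so the first limit is zero and the second is positive. Hypotheses b) and c) of Theorem 0.2 hold, and (4.1) gives the hypothesis on $B$.

For large $i$, then, $X_i$ is projective, has an elliptic fibration, and satisfies $h^2(\mathcal O_{X_i})=0$. Serre duality gives $h^1(\mathcal O_{X_i})=0$. This is a contradiction. The last sentence of the theorem follows from the boundedness of elliptic Calabi–Yau threefolds [7, 5]. $\bullet$

*Remark 4.3.* The base of an elliptic fibration on a simply connected Calabi–Yau threefold is rational with quotient singularities [13]. For the limits of such fibrations, irreducibility is therefore the only extra hypothesis in Theorem 0.1.

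It is automatic over $\mathbf P^2$. The limiting form $\omega_g$ has bounded local potentials [18]. A parallel splitting would give $\omega_g=\omega'+\omega''$ with both terms closed, semipositive and of rank one. They extend by zero to closed positive currents. Their local potentials are bounded above and have bounded sum, so they are bounded. The class of $\omega'$ would then be nonzero with square $\int_{B^\circ}\omega'\wedge\omega'=0$, which is impossible on $\mathbf P^2$.
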